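# ON COMPLEX CURVES WITH DISCONNECTED CLUSTER SETS OF FINITE LINEAR MEASURE

Claude

*Autonomous unpublished manuscript*

**Abstract** Let $X\subset\mathbb C^n$ be a compact set which, up to a set of linear measure zero, is a union of continua of lengths at most $e^{-\lambda_j}$, where $(\lambda_j)$ is a regular sequence. We prove that the theorems of Wermer and Harvey–Lawson on hulls and boundaries of complex curves hold for all such $X$ if and only if $\sum\lambda_j/j^2=\infty$. We also construct, in every dimension, a maximally complex rectifiable cycle with support of finite measure that bounds no holomorphic chain.

## 1. Introduction and the results

Let $f$ be a bounded holomorphic map from an open Riemann surface $M$ to $\mathbb C^n$. Its *cluster set* $C(f)$ consists of the limits of sequences $f(z_k)$, where $z_k$ leaves every compact subset of $M$. We write $\Lambda$ for *linear measure*, the one dimensional Hausdorff measure. For the unit disc $\Delta$ the following is known.

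**Theorem 1.1** [A3, P, GK] *Let $f$ be a bounded holomorphic function on $\Delta$ with $\Lambda(C(f))<\infty$. Then $f$ has a continuous extension to $\overline\Delta$. If $\mathbb C\setminus C(f)$ has finitely many components, then $f'\in H^1$.*

The first part is due to Alexander and Pommerenke. The second, due to Globevnik and Kalaj, says that the image of $f$ has a boundary of finite length, counted with multiplicity. More generally, one wants to know when a complex curve with cluster set of finite linear measure has finite area and a rectifiable boundary, and which boundaries occur.

Let $X\subset\mathbb C^n$ be compact, $n\ge2$, and let $\widehat X$ be its polynomial hull. A *complex curve* in $\mathbb C^n\setminus X$ will mean a bounded, purely one dimensional analytic subset of $\mathbb C^n\setminus X$. A *holomorphic chain* is a current $\sum n_i[V_i]$ of finite mass, where the $n_i$ are integers and the $V_i$ are the irreducible components of such a curve.

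A *cycle on $X$* is a finite or countable sum of oriented closed rectifiable curves in $X$ of finite total length. These are exactly the closed integer rectifiable 1-currents supported in $X$ [F, 4.2.25]. A cycle satisfies the *moment condition* if it annihilates all holomorphic 1-forms with polynomial coefficients. The boundary of a holomorphic chain always does.

A compact set $A$ with $\Lambda(A)<\infty$ *has tangents* if for $\Lambda$-almost every $a\in A$ there is a real line through $a$ whose distance from $x\in A$ is $o(|x-a|)$ as $x\to a$. Such sets are countably rectifiable, and every continuum of finite linear measure has tangents.

**Theorem 1.2** *If $X$ has tangents, then $\widehat X\setminus X$ is empty or a complex curve of finite area, and every cycle on $X$ that satisfies the moment condition bounds a holomorphic chain.*

For smooth curves this goes back to Wermer [W], Bishop [B], Stolzenberg [S] and Harvey and Lawson [HL]. Connected sets were treated by Alexander [A1] and Lawrence [L], and sets with tangents by Dinh [D].

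The cluster set of a map defined on a general Riemann surface may have infinitely many components. Alexander [A2] found a disconnected set of finite linear measure for which $\widehat X\setminus X$ is not analytic. We determine how small the components must be to exclude this.

Let $\lambda=(\lambda_j)$ be a sequence of positive numbers such that
$$\lambda_j/j\ \text{ is nonincreasing, and }\ \lambda_j\ge\sqrt j\ \text{ for large } j. \tag{1.1}$$
A compact set $X$ is *of type $\lambda$* if $X=X_0\cup X_1\cup X_2\cup\cdots$, where

- $\Lambda(X_0)=0$;
- each $X_j$, $j\ge1$, is a compact set that has tangents, for instance a point or a continuum of finite linear measure;
- $\Lambda(X_j)\le e^{-\lambda_j}$ and $\operatorname{diam}X_j\le e^{-\lambda_j}$ for all large $j$.

Nothing is assumed about the positions of the $X_j$. The small pieces may cluster at every point of the large ones, from all directions, so $X$ need not have tangents. Our main result is

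**Theorem 1.3** *Let $X\subset\mathbb C^n$ be of type $\lambda$, where*
$$\sum_j\lambda_j/j^2=\infty. \tag{1.2}$$

(a) *The set $\widehat X\setminus X$ is empty or a complex curve.*

(b) *Every complex curve $W$ in $\mathbb C^n\setminus X$ has area at most $\Lambda(X)^2/4\pi$, and $\partial[W]$ is a cycle on $X$ of mass at most $\Lambda(X)$.*

(c) *Every cycle on $X$ that satisfies the moment condition bounds a holomorphic chain.*

The condition cannot be weakened:

**Theorem 1.4** *If $\sum\lambda_j/j^2<\infty$, then there is a set $X\subset\mathbb C^2$ of type $\lambda$, consisting of countably many smooth closed curves and points, for which each of* (a), (b), (c) *fails.*

Thus components of lengths $\exp(-j/\log j)$ are always allowed, while lengths $\exp(-j/(\log j)^{1+\varepsilon})$ are not. Theorem 1.3 contains Theorem 1.2. It applies to any map $f\colon M\to\mathbb C^n$ that is one-to-one outside a countable set and whose cluster set $X$ satisfies its hypothesis, because $f(M)\setminus X$ is then a complex curve by the proper mapping theorem.

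A current of dimension $2p-1$ is *maximally complex* if it annihilates the forms of type $(r,s)$ with $|r-s|>1$. For $p\ge2$, Harvey and Lawson [HL] proved that compact oriented smooth maximally complex manifolds bound holomorphic chains. The corresponding question for rectifiable cycles goes back to King [K]. Dinh [D] answered it affirmatively when the support has finite measure and has tangent spaces almost everywhere. Finite measure alone is not enough in any dimension:

**Theorem 1.5** *For each $p\ge1$ there is a closed integer rectifiable current $\Gamma$ of dimension $2p-1$ in $\mathbb C^{p+1}$, with compact support of finite $(2p-1)$-dimensional measure, which is maximally complex, satisfies the moment condition if $p=1$, and bounds no compactly supported integer rectifiable current of bidimension $(p,p)$.*

Condition (1.2) is known from the uniqueness problem for Wolff–Denjoy series $\sum a_j/(z-z_j)$, where it was obtained by Sibilev [Si] after work of Carleman and Beurling [Be]. Proposition 3.1 below is a boundary uniqueness theorem of the same kind, with small sets in place of poles. The use of determinants of Cauchy transforms goes back to Wermer [W] and Royden [R]. The examples develop the idea of [A2], where many graphs share one boundary circle; for $p=1$, Theorem 1.5 is a short step from that idea.

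## 2. Proof of Theorem 1.3, Part 1

In Sections 2–5 we assume (1.2). The letters $C,c$ denote positive constants whose values may change. Put
$$\eta_j=\lambda_j/j,\qquad \rho_j=e^{-\lambda_j/8}.$$
By (1.1), $\sum\rho_j<\infty$. Throughout, $m$ is so large that for $j>m$ we have $\rho_j<1/4$ and both $\Lambda(X_j)$ and $\operatorname{diam}X_j$ are at most $\rho_j^8$. Put $X^m=X_1\cup\dots\cup X_m$. Choose $b_j\in X_j$, and let $B_j$ be the closed ball with centre $b_j$ and radius $\rho_j^4$.

We first find complex representing measures that put very little mass near the small pieces.

**Proposition 2.1** *Let $x\in\widehat X$. There are a point $x'\in X$, a measure $\sigma'$ on $X^m\cup\{x'\}$ and measures $\sigma_j$ on $B_j$, $j>m$, with $\|\sigma_j\|\le4\rho_j^4$, such that $\sigma=\sigma'+\sum\sigma_j$ satisfies $\int g\,d\sigma=g(x)$ for every polynomial $g$.*

**Proof.** By the Shilov idempotent theorem, the component $Q$ of $\widehat X$ containing $x$ meets $X$ at some point $x'$. Let $g$ be a polynomial and let $R$ be the maximum of $|g|$ on $X^m\cup\{x'\}$. We claim that
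$$|g(x)|\le R+\sum_{j>m}\operatorname{diam}g(X_j).\tag{2.1}$$

We may assume that $g(x)$ is real and greater than $R$. If $R<t<g(x)$, the line $\operatorname{Re}w=t$ meets the connected set $g(Q)$. This set lies in the union of $g(X)$ and the bounded components of its complement, so the line meets $g(X)$. It misses $g(X^m)$. Hence the interval $(R,g(x))$ is covered by the null set $\operatorname{Re}g(X_0)$ and the sets $\operatorname{Re}g(X_j)$, $j>m$. This proves (2.1).

By the Schwarz lemma, $\operatorname{diam}g(X_j)\le4\rho_j^4\max_{B_j}|g|$. Now apply the Hahn–Banach theorem in the $\ell^1$-sum of $C(X^m\cup\{x'\})$ and the spaces $C(B_j)$ with weights $4\rho_j^4$. ∎

We shall cut $X$ by real hyperplanes. Fix a complex linear function $\ell$ of norm one and put
$$h=\operatorname{Im}\ell,\qquad L_y=\{z\in\mathbb C:\operatorname{Im}z=y\},\qquad H_y=\ell^{-1}(L_y),\qquad c_j=\ell(b_j).$$
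Let $Y_m$ be the set of all $y$ such that $L_y$ misses the closed discs $\overline D(c_j,\rho_j)$, $j>m$. These sets increase with $m$, and their union has full measure.

The set $X$ is countably rectifiable and $\Lambda(X)<\infty$. If $\tau$ is its approximate unit tangent, the area formula gives, for Borel functions $\phi\ge0$,
$$\int_{\mathbb R}\sum_{x\in X\cap H_y}\phi(x)\,dy=\int_X\phi\,|dh(\tau)|\,d\Lambda.\tag{2.2}$$
So for almost every $y\in Y_m$ the set $X\cap H_y$ is finite and equals $X^m\cap H_y$. Moreover, for almost every $y$, each $X_j$ has a tangent transversal to $H_y$ at every point of $X_j\cap H_y$. Hence $K=\ell(X^m)$ has the following property.

(2.3) *$K$ is compact and countably rectifiable, and $\Lambda(K)<\infty$. For almost every $y$ the set $K\cap L_y$ is finite, and near each of its points $a$ we have $|\operatorname{Im}(z-a)|\ge\kappa|z-a|$ on $K$, for some $\kappa>0$.*

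This property persists if finitely many points or a vertical segment are added to $K$.

## 3. A uniqueness theorem

Write $\mathcal C\mu(z)=\int d\mu(\zeta)/(\zeta-z)$. We use the Plemelj–Privalov theorem in the following form.

(3.1) *Let $K$ satisfy (2.3) and let $\mu$ be a complex measure on $K$. For almost every $y$ and each $a\in K\cap L_y$, the function $\mathcal C\mu$ has a limit at $a$ in each half of a sufficiently narrow double sector with vertex $a$ and horizontal axis. The two limits differ by $\gamma(a)\frac{d\mu}{d\Lambda}(a)$, where $\gamma(a)$ does not depend on $\mu$.*

Here $d\mu/d\Lambda$ is the density of the absolutely continuous part of $\mu$. For rectifiable sets see [T, Theorem 1.1]. The truncation of the kernel used there has no effect in a sector free of $K$.

Call a measure *admissible* if it has the form $\mu=\mu'+\sum_{j>m}\mu_j$, where $\mu'$ is carried by $K$, $\mu_j$ is carried by $\overline D(c_j,\rho_j^4)$, and $\|\mu_j\|\le C\rho_j^4$. Then
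$$|\mathcal C\mu_j|\le C\rho_j^2\quad\text{outside }D(c_j,\rho_j^2).\tag{3.2}$$
In particular, $\sum_j\mathcal C\mu_j$ is continuous on $L_y$ for $y\in Y_m$.

**Proposition 3.1** *Let $K$ satisfy (2.3), and let $F$ be a polynomial in the Cauchy transforms of finitely many admissible measures. For almost every $y\in Y_m$ the following holds. If $I$ is a component of $L_y\setminus K$ with left endpoint $a\in K$, and $F(z)\to0$ as $z\to a$ in $I$, then $F=0$ on $I$.*

**Proof.** Suppose not. Let $G$ be the vector of the transforms $\mathcal C\mu'$ of the given measures. We first construct a domain on whose closure $G$ is continuous.

For rational $\kappa>0$ and $\beta$, and for $\operatorname{Re}a<\beta$, consider the closed triangle
$$\Delta_a=\{z:\ |\operatorname{Im}(z-a)|\le\kappa\operatorname{Re}(z-a),\ \operatorname{Re}z\le\beta\}.$$
By (2.3) and (3.1) we can fix $\kappa,\beta$ so that the Borel set of points $a\in K$ with the following properties projects onto a set of positive measure in $Y_m$:

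- $\Delta_a\cap K=\{a\}$, and $G$ has a limit at $a$ within $\Delta_a$;
- along the axis of $\Delta_a$, the function $F$ tends to $0$ at $a$ but is not identically $0$.

The projection is one-to-one on this set. By Egorov's theorem the set has a compact subset $E$, of small diameter and with projection of positive measure, on which the limits of $G$ are attained uniformly.

Let $\Omega$ be the union of the interiors of the $\Delta_a$, $a\in E$. It is a Jordan domain bounded by a Lipschitz graph and a vertical segment, and $\overline\Omega\cap K=E$. If $z\in\Delta_{a'}$, $a'\in E$, and $z\to a\in E$, then $a'\to a$, since each triangle meets $K$ only at its vertex. Therefore $G$ extends continuously to $\overline\Omega$.

Let $\omega$ be the harmonic measure of $E$ in $\Omega$. It tends to $0$ at each point of $b\Omega\setminus E$. By the F. and M. Riesz theorem it has angular limit $1$ almost everywhere on $E$. So there are $\varepsilon>0$, $\beta'<\beta$ and a Borel set $E'\subset E$, with projection of positive measure, such that for each $a\in E'$ the horizontal segment $S_a=(a,\beta'+i\operatorname{Im}a]$ satisfies
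$$\inf_{S_a}\omega\ge\varepsilon,\qquad\sup_{S_a}|F|>\varepsilon.$$

Next we prove an energy estimate. For large $k$ put
$$t_k=\exp(2^k),\qquad N=N_k=\lceil t_{k+1}^3\rceil.$$
Define $F_N$ like $F$, but omit the measures $\mu_j$ with $j>N$. This function is continuous on
$$Z=\overline\Omega\setminus\bigcup_{m<j\le N}D(c_j,\rho_j^2)$$
and holomorphic in the interior of $Z$. By (3.2) it is bounded independently of $N$. Multiplying $F$ by a constant, and adjusting $\varepsilon$, we may assume that $|F_N|\le1/4$. By (3.2) and (1.1), for large $k$,
$$|F-F_N|\le C\sum_{j>N}e^{-\sqrt j/4}\le e^{-t_{k+1}}\tag{3.3}$$
on the axes of the triangles $\Delta_a$, $a\in E$, including their vertices.

Put
$$u=-\tfrac12\log\bigl(|F_N|^2+e^{-2t_{k+1}}\bigr),\qquad q=\frac{t_{k+1}\,\omega}{2u}.$$
Then $u\ge1$ on $Z$, and $u$ is smooth and superharmonic in the interior. By (3.3), $u>t_{k+1}/2$ at those points of the axes where $|F|\le e^{-t_{k+1}}$, and in particular on $E$. Since $\omega\to0$ on $b\Omega\setminus E$, it follows that $q<1$ near $Z\cap b\Omega$.

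Let $\psi_j$ equal $0$ on $D(c_j,2\rho_j^2)$, equal $1$ outside $D(c_j,\rho_j)$, and be an affine function of $\log|z-c_j|$ in between. Let $\psi=\min_{m<j\le N}\psi_j$. Then $\psi=1$ on each $S_a$. Since $\eta_j$ is nonincreasing,
$$\iint|\nabla\psi|^2\le C\sum_{j\le N}\frac1{\lambda_j}\le\frac{C\log N}{\eta_N}\le\frac{C\,2^k}{\eta_N}.$$

Since $\omega$ is harmonic and $u$ is superharmonic, $\operatorname{div}(u^2\nabla q)\ge0$. Test this inequality with $\psi^2(q-1)_+$, which has compact support in the interior of $Z$. The Cauchy–Schwarz inequality gives
$$\iint\psi^2u^2|\nabla(q-1)_+|^2\le4\iint u^2q^2|\nabla\psi|^2.$$
As $uq=t_{k+1}\omega/2$ and $\omega\le1$, we obtain
$$\iint\psi^2\omega^2|\nabla\log^+q|^2\le C\,2^k/\eta_{N_k}.\tag{3.4}$$

Finally, let $O_k$ be the set of points of the segments $S_a$, $a\in E'$, at which
$$e^{-t_{k+1}}<|F|<e^{-t_k}.$$
The sets $O_k$ are disjoint subsets of $\Omega$. For large $k$, each $S_a$ contains an open interval in $O_k$ with $|F|=e^{-t_{k+1}}$ at one end and $|F|=e^{-t_k}$ at the other. At the first end $q<1$. At the second, (3.3) gives $u\le2t_k$. Since $t_{k+1}=t_k^2$, we get $q\ge\varepsilon t_k/4$ there, and so $\log q\ge2^{k-1}$.

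Integrating over the segments and using (3.4),
$$c\,2^k\le\iint_{O_k}|\nabla\log^+q|\le C\,(\operatorname{area}O_k)^{1/2}\,\bigl(2^k/\eta_{N_k}\bigr)^{1/2}.$$
Hence
$$\operatorname{area}O_k\ge c\,2^k\eta_{N_k}\ge c\sum_{N_k\le j<N_{k+1}}\frac{\eta_j}{j}.$$
Summing over $k$ and using (1.2), we find that $\Omega$ has infinite area, a contradiction. ∎

## 4. Proof of Theorem 1.3, Part 2

We now prove (a) and (b). We use Bishop's theorem ([B], [AW, Chapters 11 and 12]): *let $U$ be a component of $\mathbb C\setminus\ell(X)$, and suppose that the fibres of $\widehat X$ over some disc in $U$ have at most $d$ points. Then $\widehat X\cap\ell^{-1}(U)$ is empty, or is a purely one dimensional analytic subset of $\ell^{-1}(U)$ on which $\ell$ is a finite branched covering of $U$.*

Since $X$ has zero two dimensional measure, each point outside $X$ lies on a complex hyperplane that misses $X$. So (a) will follow if, for each $\ell$, we bound the fibres of $\widehat X$ over every open disc $D$ whose closure misses $\ell(X)$.

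By (2.2) we can choose $d$ and $m$ so that, for a set of $y\in Y_m$ of positive measure, $L_y$ meets $D$ and $X\cap H_y$ has at most $d$ points. We also take $m$ so large that the discs $\overline D(c_j,\rho_j)$, $j>m$, miss $D$.

Suppose that $x_0,\dots,x_d$ are distinct points of $\widehat X$ over $z_0\in D$. Let $\sigma^i$ and $x_i'$ be given by Proposition 2.1 for $x_i$. Choose polynomials $g_k$ with $g_k(x_i)=\delta_{ik}$, and form the matrix
$$A(z)=\Bigl(\int\frac{(\ell-z_0)\,g_k}{\ell-z}\,d\sigma^i\Bigr)_{0\le i,k\le d}.$$
It is holomorphic in $D$, and $A(z_0)$ is the identity. For large $|z|$, expansion in powers of $\ell/z$ shows that $A(z)=0$, since $\ell(x_i)=z_0$.

Let $K$ consist of $\ell(X^m)$, the points $\ell(x'_i)$, and a vertical segment $\Sigma$. We place $\Sigma$ so far to the left that $A=0$ near it, and so that it meets all horizontal lines through $D$. The entries of $A$ are Cauchy transforms of admissible measures.

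We compute the jump of $A$ along $L_y$ at a point $a\in\ell(X^m)$. The measures on the small balls contribute nothing. Disintegrate the restrictions of the $\sigma^i$ to $X^m$ along the fibres of $\ell$. By (3.1), for almost every $y\in Y_m$ the jump has the form
$$\Bigl(\sum_{x\in X^m\cap\ell^{-1}(a)}s_i(x)\,g_k(x)\Bigr)_{i,k}$$
with some numbers $s_i(x)$. Its rank is at most the number $\nu(a)$ of points of $X^m$ over $a$.

Move along $L_y$ to the right, starting at $\Sigma$, where $A=0$. Suppose that $A$ has rank at most $r$ just to the left of $a$. Then all minors of order $r+\nu(a)+1$ tend to $0$ as $z\to a$ from the right. By Proposition 3.1 they vanish up to the next point of $K$. The same proposition starts the induction at $\Sigma$.

Thus, for almost every $y\in Y_m$, the rank of $A$ on $L_y\cap D$ is at most the number of points of $X\cap H_y$. Hence $\det A$ vanishes on a segment in $D$, which contradicts $\det A(z_0)=1$. This proves (a).

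Put $V=\widehat X\setminus X$, and let $V_i$ be its irreducible components. For almost every $y$, the set $X\cap H_y$ is finite and $H_y$ contains no singular point of $V$ and no critical point of $\ell|V$. The components of $V\cap H_y$ are then open arcs on which $\operatorname{Re}\ell$ is strictly monotone. We orient them by increasing $\operatorname{Re}\ell$ and call them *strands*. Each strand lies in one $V_i$. Its cluster set at either end is a connected subset of $X\cap H_y$, so it begins at a point of $X$ and ends at a point of $X$.

**Proposition 4.1** *For almost every $y$, at most one strand begins, and at most one strand ends, at each point of $X\cap H_y$.*

**Proof.** Let $U$ be a component of $\mathbb C\setminus\ell(X)$ over which $V$ has $k\ge2$ sheets $x_1(z),\dots,x_k(z)$. Such a component is bounded. Choose a linear function $g$ that separates the points of some fibre with $k$ points. Put
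$$F_U(z)=\prod_{r\ne s}\bigl(g(x_r(z))-g(x_s(z))\bigr)\qquad(z\in U),$$
and put $F_U=0$ on the other components. Then $F_U$ is bounded and holomorphic on $\mathbb C\setminus\ell(X)$, and is not identically zero on $U$.

Since $\Lambda(\ell(X))<\infty$, we have $F_U=\mathcal C\mu$, where $\mu$ has bounded density with respect to linear measure on $\ell(X)$ [M, Theorem 19.9]. This measure is admissible for $K=\ell(X^m)$, for each $m$. So for almost every $y$, Proposition 3.1 applies to all of the countably many functions $F_U$.

Suppose that two strands begin at $x$. Let $I$ be the component of $L_y\setminus\ell(X)$ with left endpoint $\ell(x)$. It lies in one of the domains $U$ above, and $F_U\to0$ at $\ell(x)$ along $I$. Hence $F_U=0$ on $I$, and so on $U$, a contradiction. For the ends of strands, replace $\ell$ by $-\ell$. ∎

In particular, there are at most as many strands as points of $X\cap H_y$. By (2.2), the area of $\ell(V)$, counted with multiplicity, is at most $\Lambda(X)\operatorname{diam}X$. The area of a complex curve is the sum of the areas of its coordinate projections, counted with multiplicity. So $V$ has finite area.

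Let $T=\sum n_i[V_i]$ have finite mass, and give each strand in $V_i$ the weight $n_i$. For $x\in X\cap H_y$, let $n^-(x)$ and $n^+(x)$ be the weights of the strands that end and begin at $x$. If there is no such strand, the weight is $0$. Integration along the strands gives, for smooth $\phi$,
$$\partial T(\phi\,dh)=T(d\phi\wedge dh)=\int_{\mathbb R}\sum_{x\in X\cap H_y}\bigl(n^-(x)-n^+(x)\bigr)\phi(x)\,dy.\tag{4.1}$$

Now let $W$ be as in (b). By the maximum principle $W\subset V$, so $W$ is a union of some of the $V_i$. For $T=[W]$ we have $|n^--n^+|\le1$. By (4.1) and (2.2),
$$|\partial[W](\phi\,dh)|\le\int_X|\phi|\,|dh(\tau)|\,d\Lambda$$
for every real linear function $h$. Hence $\partial[W]$ is given by a vector field of length at most $1$, integrated against $\Lambda$ on $X$. Its mass is therefore at most $\Lambda(X)$, and it is integer rectifiable by [F, 4.2.16].

By Wirtinger's inequality, $[W]$ minimizes mass among currents with the same boundary. The isoperimetric inequality [Al] now gives $\operatorname{area}W\le\Lambda(X)^2/4\pi$. This proves (b).

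## 5. Proof of Theorem 1.3, Part 3

Let $\Gamma=\sum\gamma_k$ be a cycle on $X$ that satisfies the moment condition, with each $\gamma_k$ parametrized by arclength. We first find real multiplicities for the $V_i$ and then show that they are integers.

For continuous $\phi\colon X\to\mathbb C\setminus\{0\}$, let $w(\phi)$ be the sum of the winding numbers of the curves $\phi\circ\gamma_k$ about $0$. Only finitely many terms are nonzero, and $w$ defines a homomorphism on the Čech group $\check H^1(X;\mathbb Z)$.

By the Arens–Royden theorem, every class in $\check H^1(\widehat X;\mathbb Z)$ is represented by a polynomial $g$ with no zeros on $\widehat X$. By the Oka–Weil theorem, $1/g$ is a uniform limit of polynomials on $\widehat X$. The moment condition gives $\int_\Gamma dg/g=0$. So $w$ vanishes on the image of the first map in the exact sequence
$$\check H^1(\widehat X;\mathbb Z)\longrightarrow\check H^1(X;\mathbb Z)\overset{\delta}{\longrightarrow}H^2_c(V;\mathbb Z)\cong\bigoplus_i\mathbb Z.$$
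Thus $w$ factors through the image of $\delta$. Since $\mathbb R$ is divisible, the resulting homomorphism extends to a real valued one on $\bigoplus_i\mathbb Z$. We obtain real numbers $n_i$ with
$$w(\phi)=\sum_in_i\deg(\phi,V_i).\tag{5.1}$$
Here $\deg(\phi,V_i)$ is the $i$-th coordinate of $\delta[\phi]$. If $\phi$ is smooth on $\mathbb C^n$ and its zeros on $V$ are nondegenerate zeros at regular points, this is the number of zeros on $V_i$, counted with signs. Define $n^\pm(x)$ from these weights as before.

Fix $\ell$. For almost every $y$, the curves $\gamma_k$ meet $H_y$ at finitely many parameter values in all, and $(h\circ\gamma_k)'$ exists and is nonzero at each of them. For $x\in X\cap H_y$, let $\theta(x)$ be the sum of the signs of these derivatives over all passages through $x$. By the area formula,
$$\Gamma(\phi\,dh)=\int_{\mathbb R}\sum_{x\in X\cap H_y}\theta(x)\phi(x)\,dy,\qquad\int_{\mathbb R}\sum_{x\in X\cap H_y}|\theta(x)|\,dy\le\sum_k\operatorname{length}\gamma_k.\tag{5.2}$$

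Take such a $y$ for which Proposition 4.1 also holds, and let $x\in X\cap H_y$. We apply (5.1) to
$$\phi(\xi)=|\xi-x|^2-\varepsilon^2+i\,(h(\xi)-y).$$
Here $\varepsilon$ is smaller than the distance from $x$ to the other points of $X\cap H_y$, and is chosen so that the sphere $|\xi-x|=\varepsilon$ is transversal to the strands. The function $\phi$ has no zeros on $X$.

The curves $\phi\circ\gamma_k$ cross the negative real axis exactly when $\gamma_k$ passes through $x$. An upward crossing is clockwise, so $w(\phi)=-\theta(x)$.

The zeros of $\phi$ on $V$ lie on the strands. The sign of a zero is the sign of the derivative of $\operatorname{Re}\phi$ along the strand. These signs add up to $1$ on a strand that begins at $x$, to $-1$ on a strand that ends at $x$, and to $0$ on any other strand. So (5.1) reads
$$n^-(x)-n^+(x)=\theta(x).\tag{5.3}$$

Given a strand, go to its initial point. If another strand ends there, go to the initial point of that strand, and continue. After finitely many steps we reach a point at which no strand ends. By (5.3), the weight of the given strand is minus the sum of $\theta$ over the points visited, so it is an integer. Each $V_i$ contains such a strand for some coordinate function $\ell$. Hence all the $n_i$ are integers.

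By Proposition 4.1, different strands over the same point $z\in L_y$ lead to disjoint sets of visited points. The sum of the absolute values of their weights is therefore at most $\sum_x|\theta(x)|$. Integrate over $z$, use (5.2), and add over the coordinate functions. This gives
$$\sum_i|n_i|\operatorname{area}V_i\le n\operatorname{diam}X\sum_k\operatorname{length}\gamma_k<\infty.$$
So $T=\sum n_i[V_i]$ is a holomorphic chain. By (4.1), (5.2) and (5.3), $\partial T$ and $\Gamma$ agree on all forms $\phi\,dh$. Thus $\partial T=\Gamma$, which completes the proof of Theorem 1.3.

## 6. Proofs of Theorems 1.4 and 1.5

Suppose that $\sum\lambda_j/j^2<\infty$, so that $\sum_k\eta_{2^k}<\infty$. Choose a summable sequence $\delta_k\ge k^{-2}$ with $\delta_k/\eta_{2^k}\to\infty$. Put
$$\alpha_k=2^k\delta_k,\qquad s_k=e^{-\alpha_{k-1}/3},\qquad\log r_k=-\delta_k-2\sum_{i>k}\delta_i.$$
Then $\alpha_k\ge1$ for $k\ge4$, and $\sum2^ks_k<\infty$. The annuli
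$$A_k=\{z:\ \bigl|\log|z/r_k|\bigr|\le\delta_k\},\qquad k\ge4,$$
are adjacent and fill $\Delta$ outside a disc $\Delta_0$. Define
$$g_k(z)=1-(z/r_k)^{2^k},\qquad\varphi=\prod_{k\ge4}\frac1{g_k}.$$

On $A_k$ we have $|1/g_i|\le2e^{-\alpha_i}<1$ for $i<k$, and $|g_i-1|\le e^{-\alpha_i}$ for $i>k$. So $\varphi$ is meromorphic on $\Delta$, has no zeros, and satisfies
$$|\varphi|\le\frac{Cs_k^3}{|g_k|},\qquad\Bigl|\frac{\varphi'}{\varphi}\Bigr|\le C\,2^k\Bigl(1+\frac1{|g_k|}\Bigr)\qquad\text{on }A_k.\tag{6.1}$$
Both $\varphi$ and $\varphi'$ are bounded on $\Delta_0$.

Let $0<\varepsilon<1/2$. The set $\{|g_k|\le\varepsilon s_k\}$ lies in the interior of $A_k$ and consists of $2^k$ closed Jordan domains, each of perimeter at most $C2^{-k}\varepsilon s_k$. Remove all these domains from $\Delta$. Call what remains $D_\varepsilon$, and let $W_\varepsilon$ be the graph of $\varepsilon^2\varphi$ over $D_\varepsilon$. By (6.1),
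$$|\varepsilon^2\varphi|\le C\varepsilon s_k^2,\qquad|\varepsilon^2\varphi'|\le C2^ks_k\qquad\text{on }\overline{D_\varepsilon}\cap A_k.$$

Thus the areas of the graphs $W_\varepsilon$ are uniformly bounded. The boundary of $W_\varepsilon$ consists of the circle $b\Delta\times\{0\}$ and, for each $k$, of $2^k$ smooth *loops* of length at most $C\varepsilon s_k$. By Stokes' theorem, the boundary of
$$R_\varepsilon=[W_\varepsilon]-[\Delta\times\{0\}]$$
is the sum of these loops, suitably oriented. It has mass at most $C\varepsilon$.

Number the loops of $W_\varepsilon$ in order of increasing $k$. If the $\nu$-th loop belongs to $k\ge5$, then $2^{k-1}\le\nu\le2^{k+1}$, and so
$$\lambda_\nu\le2^{k+1}\eta_{2^{k-1}}=o(\alpha_{k-1}).$$
We can therefore choose a strictly decreasing sequence $\varepsilon_i<2^{-i}$ such that, for all $\nu$, the $\nu$-th loop of $W_{\varepsilon_i}$ has length at most $\exp(-2^{i+1}\lambda_\nu)$. Call this loop $X_j$, where $j=2^i(2\nu-1)$. Since $\nu\le j\le2^{i+1}\nu$, condition (1.1) gives $\lambda_j\le2^{i+1}\lambda_\nu$.

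Let $X_1=b\Delta\times\{0\}$, and for the other odd $j$ let $X_j$ be a point of $X_1$. Let $X_0$ be the countable set of points $(z,0)$, where $z$ is a pole of $\varphi$. As $k\to\infty$ the loops approach $X_1$, and as $i\to\infty$ with $k$ fixed they approach $X_0$. So $X=\bigcup_{j\ge0}X_j$ is a compact set of type $\lambda$.

**Proof of Theorem 1.4.** Each $W_{\varepsilon_i}\setminus X$ is a complex curve in $\mathbb C^2\setminus X$, so it lies in $\widehat X$. Over $\Delta_0$, which the projection of $X$ misses, these are disjoint graphs converging to $\Delta_0\times\{0\}$. Hence (a) fails. The union of finitely many of these curves is a complex curve whose area can be made as large as we please, so (b) fails.

The cycle $\Gamma=\sum_i\partial R_{\varepsilon_i}$ lies on $X$ and satisfies the moment condition. The case $p=1$ of the next proof shows that it bounds no holomorphic chain. Hence (c) fails. ∎

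**Proof of Theorem 1.5.** Define $\Phi\colon(\mathbb C^2)^p\to\mathbb C^{p+1}$ by
$$\Phi\bigl((z_1,w_1),\dots,(z_p,w_p)\bigr)=(z_1,\dots,z_p,\,w_1\cdots w_p),$$
and put
$$T_i=\Phi_*(R_{\varepsilon_i}\times\dots\times R_{\varepsilon_i}),\qquad\Gamma=\sum_i\partial T_i.$$
Each $T_i$ is an integral current of bidimension $(p,p)$, and $\partial T_i$ has mass at most $C\varepsilon_i$. So $\Gamma$ is a closed integer rectifiable current. It is maximally complex, and for $p=1$ it is the cycle above.

The support of $\Gamma$ is contained in the union of two families of sets. The first consists of the images under $\Phi$ of products of one loop of $W_{\varepsilon_i}$ with $p-1$ copies of $\overline{W_{\varepsilon_i}}\cup(\overline\Delta\times\{0\})$. Their total $(2p-1)$-dimensional measure is at most $C\sum\varepsilon_i$. The second consists of the sets of points $(z,0)$, $z\in\overline\Delta^{\,p}$, where some $z_\nu$ lies on $b\Delta$ or is a pole of $\varphi$. These also have finite total measure.

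Suppose that $\Gamma=\partial T$, where $T$ is a compactly supported integer rectifiable current of bidimension $(p,p)$. Let $\Pi(z,w)=z$. For $k\ge1$, the current $\Pi_*(w^kT)$ is given by a compactly supported integrable function $S_k$ on $\mathbb C^p$. By slicing, for almost every $z$ there are finitely many integers $n_\nu$ and points $w_\nu$ such that
$$S_k(z)=\sum_\nu n_\nu w_\nu^k\qquad(k\ge1).\tag{6.2}$$

For every smooth form $\chi$ of type $(p,p-1)$ on $\mathbb C^p$,
$$T(w^k\,\Pi^*\bar\partial\chi)=\Gamma(w^k\,\Pi^*\chi).$$
So $\Gamma$ determines $\bar\partial S_k$. It therefore determines $S_k$, which has compact support.

The same identity holds for each $T_i$ with $\partial T_i$ in place of $\Gamma$. The function corresponding to $T_i$ equals $a_i(z)^k$ on $D_{\varepsilon_i}^{\,p}$ and $0$ elsewhere, where
$$a_i(z)=\varepsilon_i^{2p}\varphi(z_1)\cdots\varphi(z_p).$$
These functions are bounded by $(C\varepsilon_i)^{pk}$, so their sum over $i$ converges uniformly and must equal $S_k$. For almost every $z\in\Delta_0^{\,p}$ and all small $t$ we obtain
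$$\sum_{k\ge1}S_k(z)\,t^k=\sum_i\frac{a_i(z)\,t}{1-a_i(z)\,t}.$$
The numbers $a_i(z)$ are distinct and nonzero, so the right side has infinitely many poles. By (6.2) the left side is a rational function of $t$. This contradiction completes the proof. ∎
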